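\documentclass[envcountsame]{llncs}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eproof}{\hspace{1mm}$\Box$}

\title{Self-Simulating Tile Sets\\ and the Borel Domino Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\pagestyle{plain}
\maketitle

\begin{abstract}
The Borel domino problem asks whether a given tile set can tile all orbits of every free Borel action of $\Z^2$ in a Borel way. Equivalently, it asks whether a locally checkable labelling problem on the grid has a Borel solution.

\smallskip

We prove that this problem is $\Sigma^1_2$-complete, so the obvious upper bound is exact. We place a fixed-point tile set on an elastic grid and show that its Borel tilings amount to Borel uniformizations of a prescribed $\Pi^0_2$ relation.

\smallskip

The construction also gives a tile set that is solvable modulo meagre sets and modulo null sets but has no Borel solution, and another that is solvable modulo meagre sets but not modulo null sets.
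\end{abstract}

\section{Introduction}

A \emph{tile set} is a finite collection $\tau$ of unit squares with coloured sides. A \emph{$\tau$-tiling} is a map $\Z^2\to\tau$ in which adjacent squares agree along their common side. Berger~\cite{berger} showed that no algorithm decides whether $\tau$-tilings exist.

Now let $\Z^2$ act freely, by Borel maps, on a standard Borel space $X$. We write the action as $z\mapsto z+v$. Every orbit is a copy of $\Z^2$ with no preferred origin. A \emph{Borel $\tau$-tiling of $X$} is a Borel map $t\colon X\to\tau$ such that $v\mapsto t(z+v)$ is a $\tau$-tiling for every $z$. We call $\tau$ \emph{Borel} if every free Borel action has a Borel $\tau$-tiling.

Any finite system of local rules can be effectively recoded as a tile set by passing to overlapping windows. So we work with both, and speak of \emph{solutions} of a system of rules. For example, the rules of proper $3$-colouring are Borel~\cite{gjks-borel}, while the rules of the chessboard are not.

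Every free Borel action has an equivariant Borel map into the free part of the shift $\{0,1\}^{\Z^2}$~\cite{std}, so it is enough to test this one action. Thus $\tau$ is Borel when there exist Borel codes that give a correct tiling at all points of the free part. This is a $\Sigma^1_2$ condition on $\tau$. We show that it cannot be simplified.

\begin{theorem}\label{main}
The set of Borel tile sets is $\Sigma^1_2$-complete under computable many-one reductions.
\end{theorem}

On $\Z$ the analogous problem is decidable~\cite{gr-paths}. On $\Z^2$, Gao, Jackson, Krohne and Seward~\cite{gjks-cont} proved that the version with continuous maps is $\Sigma^0_1$-complete. To our knowledge the complexity of the Borel version has remained open, with no lower bound beyond the arithmetical hierarchy.

Todor\v{c}evi\'c and Vidny\'anszky~\cite{tv} proved $\Sigma^1_2$-completeness for Borel colourability, and this was extended to graphs of bounded degree in~\cite{hom}. There the problem is fixed and the instance is hidden in the graph. Here the graph is fixed, and the only input is a finite list of tiles.

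Grids were studied systematically in~\cite{gr-grids}. Berlow, Bernshteyn, Lyons and Weilacher~\cite{bblw} then separated several notions of solvability. In particular, they found rules that are solvable modulo null sets but not modulo meagre sets. Our construction adds the following.

\textbullet\ Borel solvability on the grid has no combinatorial criterion, even if the criterion may assert the existence of an infinite object with an arithmetical property.

\textbullet\ Solvability modulo meagre sets does not imply solvability modulo null sets, and the two together do not imply Borel solvability (Theorem~\ref{separation}). We know of no earlier example of either kind on $\Z^2$.

The main tool is the fixed-point construction of Durand, Romashchenko and Shen~\cite{drs08,drs12}, with a variable zoom factor. Their tilings are rigid, which rules out Borel solutions, so we draw them on an elastic grid. The chessboard then supplies what closed conditions cannot express: it forces a certain event to happen at infinitely many levels. The main difficulty is that a tile set has no input. Whoever builds the tiling chooses all its data, including the position of the hierarchy. We combine measure and category to show that every Borel solution must nevertheless respond to every infinite binary sequence.

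Section~\ref{letters} lists the rules for a hierarchy of blocks, and Section~\ref{fixed} enforces them by a tile set. Sections~\ref{elastic} and~\ref{borelgrids} introduce elastic grids and construct them in a Borel way. Section~\ref{answering} relates Borel tilings to uniformization, with the harder direction postponed to Section~\ref{asking}. Section~\ref{hard} finishes the proof of Theorem~\ref{main}, and Section~\ref{other} gives further consequences. All distances are taken in the maximum norm.

\section{Blocks and letters}\label{letters}

Let $k_0\ge10$ be an even number, to be fixed in Section~\ref{fixed}. For $k\ge k_0$ put $N_k=2^k$, $L_{k_0}=1$ and $L_{k+1}=N_kL_k$. The compact group
$G=\varprojlim(\Z/L_k\Z)^2$
contains $\Z^2$. We call its elements \emph{phases}. A phase has a unique expansion $g=\sum_k g_kL_k$ with digits $g_k\in\{0,\dots,N_k-1\}^2$.

A phase $g$ cuts $\Z^2$ into \emph{blocks of level $k$}. These are the $L_k\times L_k$ squares whose lower left corners $v$ satisfy $g+v\equiv0\pmod{L_k}$. Each of them lies in a block of level $k+1$, its \emph{parent}, and has an \emph{address} in $\{0,\dots,N_k-1\}^2$ there. We count a block among its own ancestors. If $B_k$ is the level-$k$ block containing the origin, then its address is $g_k$. Moving the origin to $v$ replaces $g$ by $g+v$.

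A level-$k$ block is \emph{quiet} if both coordinates of its address lie between $N_k/10$ and $9N_k/10$. A phase is \emph{regular} if infinitely many $B_k$ are quiet. In this case the blocks $B_k$ exhaust $\Z^2$, and any two blocks have a common ancestor. Hence regularity does not depend on the origin.

\begin{lemma}\label{three}
Let $h\in G$ have the digits $(N_k/4,N_k/4)$. For every $g$, one of the phases $g$, $g+h$, $g+2h$ is regular.
\end{lemma}

\textbf{Proof}. Fix a level $k$ and a coordinate. The three digits are at cyclic distance at least $N_k/4-1$ from each other. The values that are not allowed for a quiet block form a cyclic interval of length at most $N_k/5+1$, which contains at most one of them. So the two coordinates exclude at most two of the three phases at level $k$. Some phase is not excluded at infinitely many levels.\eproof

\smallskip

Put $\ell(k)=\lfloor\log_2k\rfloor-1$. For even $k$, let $\sigma_k$ be the binary expansion of $k$ with its first and last digits removed. This word has length $\ell(k)$, and every binary word arises from exactly one even $k\geq2$. A block is \emph{flagged} if its level $k$ is even and its address is $(N_k/2,N_k/2)$. Flagged blocks are quiet.

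Let $R$ be a predicate on pairs of binary words of equal length, given by a program with a polynomial time bound. We say that $y\in2^\N$ \emph{answers} the \emph{question} $x\in2^\N$ if $R(x|\ell,y|\ell)$ holds for infinitely many $\ell$. Here $x|\ell$ is the prefix of length $\ell$.

A \emph{letter} of level $k$ consists of two words $\xi,\eta$ of length $\ell(k)$ and four bits $\kappa,\lambda,\varepsilon_1,\varepsilon_2\in\Z/2$. A \emph{labelling} gives every block a letter of its level, subject to three rules. In them, $B$ is a block of level $k$ and $A$ is its parent.

\smallskip

(R1) The word $\eta(B)$ is a prefix of $\eta(A)$. If $B$ is flagged, then $\xi(B)=\sigma_k$. Otherwise $\xi(B)$ is a prefix of $\xi(A)$.

(R2) If $B$ has address $(0,0)$, then $\lambda(B)=\kappa(A)$. For $i=1,2$, if the block $B'=B+L_ke_i$ also lies in $A$, then $\lambda(B')=\lambda(B)+\varepsilon_i(B)$. If $B$ has address $(N_k-1)e_i$, then $\lambda(B)+\varepsilon_i(B)=\kappa(A)+\varepsilon_i(A)$.

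(R3) Call $B$ a \emph{break} if $\xi(B)$ is not a prefix of $\xi(A)$. Call $B$ a \emph{cut} if it is a break or $R(\xi(B),\eta(B))$ holds. If $B$ is not a cut, then $\kappa(B)=\lambda(B)$.

\smallskip

Informally, the flagged ancestors of a point spell a question, and the words $\eta$ spell a proposed answer. The bit $\kappa$ chooses one of the two chessboard colourings. A block inherits this choice from its parent unless it is a cut. Since no Borel rule can choose a chessboard colouring for a whole orbit, a solution will need infinitely many cuts.

\section{Enforcing the rules}\label{fixed}

The next statement is an application of the method of~\cite{drs08,drs12}. A general framework for rules that depend on the level is given in~\cite{cgpv}. We include the construction because we need the Borel statement~(b). In this section a tile carries a letter in addition to its four colours.

\begin{proposition}\label{fp}
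Given $R$, one can compute $k_0$ and a tile set $\tau$ with letters of level $k_0$ such that the following holds.

\textup{(a)} Every $\tau$-tiling determines a phase and a labelling whose letters of level $k_0$ are those of the tiles.

\textup{(b)} Every labelling with a regular phase determines a $\tau$-tiling that carries its letters of level $k_0$.

Both maps are Borel and commute with translations.
\end{proposition}

\textbf{Proof}. For a program text $\Pi$ and a large $k$ we define a tile set $\tau_k$. Write $N=N_k$. A tile of $\tau_k$ has an address modulo $N$, its own letter of level $k$, and a parent letter of level $k+1$. These data must satisfy all the conditions in (R1)--(R3) that involve only a block and its parent. The colour of a side has three parts.

The first part is the address on the left and bottom sides. It is the address plus $e_1$ on the right side, and the address plus $e_2$ on the top side. So a tiling splits uniquely into $N\times N$ macro-tiles.

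The second part is absent on the borders of macro-tiles. On other sides it consists of the parent letter and one bit. The bit is $\lambda$ on the left and bottom, $\lambda+\varepsilon_1$ on the right, and $\lambda+\varepsilon_2$ on the top. So the tiles of a macro-tile share a parent letter $a$, and their own letters satisfy (R1)--(R3) with respect to $a$.

The third part is a \emph{signal} from a fixed finite alphabet. For large $k$, a whole colour of $\tau_k$ can be encoded by $k^2$ bits, and we fix such an encoding.

The signals are arranged as follows. On each side of a macro-tile, $(k+1)^2$ designated edges carry arbitrary bits. Opposite sides use the same positions. Wires, which may cross, copy the four resulting words $c_1,\dots,c_4$ to the bottom row of a square zone of side $\lfloor N/100\rfloor$ near the lower left corner. Each wire consists of a bounded number of straight segments. The same row must also contain $\Pi$, the number $k+1$ in unary, and the letter $a$. This can be required tile by tile, since every tile knows its address and $a$. The zone holds the space-time diagram of a fixed deterministic universal machine that runs $\Pi$ on $(k+1,a,c_1,\dots,c_4)$, and the run must accept inside the zone. We place the zone and the wires within distance $N/20$ of the left or bottom side. All other signals are blank.

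Membership in $\tau_k$ is decided by arithmetic on $k$-bit addresses, a look at one symbol of $\Pi$, and one evaluation of $R$. Now let $\Pi$ be the following program: on input $(k,b,c_1,\dots,c_4)$, decide whether $\tau_k$ contains a tile with own letter $b$ and these colours. It obtains the text $\Pi$ needed for this test by reading it from the tape. (The address and the parent letter can be read off the colours.) The running time is bounded by an explicit polynomial in $k$, whereas the zone has size exponential in $k$. So we can compute an even $k_0\ge10$ such that the layout and the computation fit for all $k\ge k_0$. Put $\tau=\tau_{k_0}$.

For $k\ge k_0$, a macro-tile of $\tau_k$ is thus the same thing as a tile of $\tau_{k+1}$, with own letter $a$, together with an $N\times N$ array of letters that satisfies the rules with respect to $a$. Indeed, the tile of $\tau_{k+1}$ determines all the signals. Two macro-tiles match exactly when the corresponding tiles of $\tau_{k+1}$ match. Grouping tiles level by level gives~(a).

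For (b), give each quiet block of level $k$ the tile of $\tau_k$ with its address, its letter, its parent's letter and blank signals. Using the given letters, expand this tile level by level into a $\tau$-tiling of the block. If one quiet block contains another, their expansions agree. Indeed, the larger expansion puts a tile with blank signals at the smaller block, and there is only one such tile with the given address and letters. The quiet blocks $B_k$ exhaust the plane, so we get a $\tau$-tiling. Each of its tiles is found by a finite search that does not depend on the origin.\eproof

\section{Elastic grids}\label{elastic}

A \emph{grid} is a map $\Phi\colon\Z^2\to\Z^2$ whose \emph{steps} satisfy
\[
\Phi(v+e_i)-\Phi(v)\in10e_i+\{-1,0,1\}^2\qquad(i=1,2).
\]
The points $\Phi(v)$ are its \emph{vertices}. We identify grids that differ by a translation of the argument. Adding up steps gives
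\begin{equation}\label{bilip}
8\|v-v'\|\le\|\Phi(v)-\Phi(v')\|\le12\|v-v'\|.
\end{equation}
Every point of $\Z^2$ is within distance $6$ of a vertex. To see this, take a vertex closest to the point in the $\ell^1$ norm. If some coordinate of the difference were at least $7$ in absolute value, one step along that coordinate would reduce it by at least $3$ and change the other by at most $1$.

Write $\pi(v)=v_1+v_2\bmod2$. Let $Y_R$ be the following system of local rules. A site is either blank or a vertex. A vertex $u$ carries a tile of $\tau$ and two vectors $d_i(u)\in10e_i+\{-1,0,1\}^2$, and the letter of the tile satisfies $\varepsilon_i=\pi(d_i(u))$. Moreover:

\textbullet\ distinct vertices are at distance at least $7$, and every $13\times13$ square contains a vertex;

\textbullet\ the site $u+d_i(u)$ is a vertex, and its tile matches the tile at $u$ as a right neighbour ($i=1$) or an upper neighbour ($i=2$);

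\textbullet\ for each $i$, every vertex has the form $u+d_i(u)$ for some vertex $u$.

\begin{lemma}\label{structure}
The solutions of $Y_R$ are exactly the $\tau$-tilings drawn on the vertices of a grid, with $\varepsilon_1,\varepsilon_2$ equal to the parities of the steps.
\end{lemma}

\textbf{Proof}. Such a drawing obeys the rules by the remarks above. Conversely, take a solution. The maps $u\mapsto u+d_i(u)$ are onto. They are injective, since two preimages of a vertex are within distance $2$. They commute, since the two compositions give vertices within distance $4$. So the orbit of one vertex is a grid carrying a $\tau$-tiling. Any vertex is within distance $6$ of this grid, and hence belongs to it.\eproof

\smallskip

By Proposition~\ref{fp}, the grid of a solution has blocks and a labelling. Let $p(B)$ be the image under $\Phi$ of the lower left corner of a block $B$. For $B$ of level $k$ with parent $A$ we have
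\begin{equation}\label{parity}
\begin{aligned}
\varepsilon_i(B)&=\pi\bigl(p(B+L_ke_i)-p(B)\bigr),\\
\lambda(B)&=\kappa(A)+\pi\bigl(p(B)-p(A)\bigr).
\end{aligned}
\end{equation}
Indeed, the first formula holds at level $k_0$. If it holds at level $k$, the first two clauses of (R2) give the second formula at level $k$, and the last clause gives the first formula at level $k+1$. Conversely, for any choice of the bits $\kappa$, the bits defined by \eqref{parity} satisfy (R2).

Consider a Borel solution on $X$. For $z\in X$, let $B_k(z)$ be the level-$k$ block that contains the vertex nearest to $z$. Ties are broken by a fixed order on vectors. Call $z$ \emph{rigid} if the blocks $B_k(z)$ exhaust the grid and only finitely many of them are cuts.

\begin{lemma}\label{chess}
The set $D$ of rigid points is Borel and invariant. There is a Borel map $\gamma\colon D\to\Z/2$ such that $\gamma(z+v)=\gamma(z)+\pi(v)$.
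\end{lemma}

\textbf{Proof}. If the blocks exhaust the grid, then $B_k(z+v)=B_k(z)$ for large $k$. This gives invariance. By (R3) and \eqref{parity}, the bit $\kappa(B_k(z))+\pi(p(B_k(z))-z)$ is eventually constant. Let $\gamma(z)$ be its limit.\eproof

\section{Borel grids}\label{borelgrids}

A \emph{phased grid} on $X$ is a Borel set of vertices with Borel steps $d_1,d_2$ that form a grid in each orbit, together with a Borel map $g$ from the vertices to $G$ such that $g(u+d_i(u))=g(u)+e_i$.

\begin{proposition}\label{grids}
Every free Borel action of $\Z^2$ has a phased grid.
\end{proposition}

This is related to Slutsky's Borel version of Katok's representation theorem~\cite{slutsky}. We need all the periods $L_k$ at once, so we give a direct proof. The first step is the marker argument of Boykin and Jackson~\cite{bj}.

\smallskip

\textbf{Proof}. Choose integers $r_n$, $n\ge k_0$, such that
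\[
10\sum_{m<n}r_m\le r_n,\qquad \sum_n 4^nL_n/r_n\le1/200.
\]

\emph{Markers.} A locally finite Borel graph has a Borel maximal independent set~\cite{kst}. So there are Borel sets $C_n$ whose points in each orbit are more than $100r_n$ apart, and which come within $100r_n$ of every point.

For $z\in X$, consider all $q\in[-100,100]^2$ that are limits of vectors $(c_n-z)/r_n$, with $c_n\in C_n$ in the orbit of $z$, along a subsequence of indices. They form a nonempty compact set that depends only on the orbit. Its lexicographically least element $q$ is a Borel function of $z$. In each orbit, translate $C_n$ by $-\lfloor r_nq\rfloor$. The separation is preserved, and now $\liminf_n\mathrm{dist}(z,C_n)/r_n=0$ for all $z$.

From now on we view an orbit as the integer points of a real plane. The \emph{core} of a marker $c\in C_n$ is the square of radius $r_n/2$ around $c$. Every bounded set lies in cores of arbitrarily high level $n$. Let $S(c)$ be the square of radius $4r_n$ around $c$.

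\emph{Cut-off functions.} Within distance $10r_n$ of $c\in C_n$, put
\[
\rho_n(v)=v-\theta(\|v-c\|/r_n)(v-c),
\]
where $\theta$ is $1$ on $[0,5]$ and decreases linearly to $0$ on $[5,10]$. Elsewhere put $\rho_n(v)=v$. The map $\rho_n$ is $4$-Lipschitz and moves points by at most $10r_n$. Hence $\phi_n=\rho_{n-1}\circ\dots\circ\rho_{k_0}$ is $4^n$-Lipschitz and moves points by at most $r_n$. (The empty composition is the identity.) If $c'\in C_m$ and $m<n$, then $\phi_n$ is constant on $S(c')$, because $\phi_m$ sends $S(c')$ into the square that $\rho_m$ collapses to $c'$.

For $c\in C_n$, let $\chi_c(v)$ be the number $3-\|\phi_n(v)-c\|/r_n$ truncated to $[0,1]$. This function is $4^n/r_n$-Lipschitz. It equals $1$ within distance $r_n$ of $c$ and vanishes outside $S(c)$. It is constant on $S(c')$ for each marker $c'$ of lower level.

\emph{Local coordinates.} For $c\in C_n$ define maps $\psi_c^m$ from the plane to $\R^2$, for $m=n,n-1,\dots,k_0$, by
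\[
\psi_c^n(v)=(v-c)/10,\qquad
\psi_c^m=\psi_c^{m+1}+\sum_{c'\in C_m}a_{c,c'}\chi_{c'}.
\]
Here $a_{c,c'}\in[0,L_m)^2$ is the unique vector that makes $\psi_c^m(c')\in L_m\Z^2$. Put $\psi_c=\psi_c^{k_0}$. The functions $\chi_{c'}$ of one level have disjoint supports, so $\psi_c(v)-(v-c)/10$ is $1/200$-Lipschitz.

We claim that for $c'\in C_m$, $m<n$, the difference $\psi_c-\psi_{c'}$ is a constant from $L_m\Z^2$ on the core of $c'$. On $S(c')$ all cut-off functions of levels above $m$ are constant. Hence $\psi_c^m-\psi_{c'}^m$ equals some $t\in L_m\Z^2$ within distance $r_m$ of $c'$.

Suppose that $j<m$ and that $\psi_c^{j+1}-\psi_{c'}^{j+1}=t$ within distance $s$ of $c'$. Since $t\in L_j\Z^2$, we have $a_{c,c''}=a_{c',c''}$ for all $c''\in C_j$ in this square. So $\psi_c^j-\psi_{c'}^j=t$ within distance $s-4r_j$ of $c'$. The total loss of radius is less than $r_m/2$, which proves the claim.

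\emph{The limit.} By the claim there is a map $\psi$ from the plane to $\R^2$ that differs from $\psi_c$ by a constant integer vector on the core of each marker $c$. It is unique up to adding an integer vector. It is a $1/200$-Lipschitz perturbation of the map $v\mapsto v/10$, so it is a bijection by the contraction principle.

For $v\in\Z^2$ the vector $u=\psi^{-1}(v+e_i)-\psi^{-1}(v)$ satisfies $\|u-10e_i\|\le\|u\|/20$, and so $\|u-10e_i\|<1$. Therefore $\Phi(v)=\lfloor\psi^{-1}(v)\rfloor$ is a grid. Define the phase of the vertex $\Phi(v)$ modulo $L_m$ to be $\psi_c(\psi^{-1}(v))$, where $c$ is any marker of level at least $m$ whose core contains $\psi^{-1}(v)$. By the claim this is well defined, and a step in direction $i$ adds $e_i$ to it.

The vertices, steps and phases do not depend on an origin in the orbit. They are obtained from the markers by finite computations with real numbers and by limits, so they are Borel.\eproof

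\smallskip

We may add an element of $G$ to all the phases of an orbit, provided that the element is a Borel function of the orbit. By Lemma~\ref{three}, we can therefore make all phases regular.

\section{Tilings that answer questions}\label{answering}

We now determine when $Y_R$ has Borel solutions. Let $\Z_3$ be the ring of $3$-adic integers. The group $\Z^2$ acts freely on $\Z_3^2$ by addition.

\begin{theorem}\label{simulation}
The following are equivalent.

\textup{(a)} There is a Borel map $F\colon2^\N\to2^\N$ such that $F(x)$ answers $x$ for every $x$.

\textup{(b)} Every free Borel action of $\Z^2$ has a Borel solution of $Y_R$.

\textup{(c)} The action on $\Z_3^2$ has a Borel solution of $Y_R$.
\end{theorem}

Clearly (b) implies (c). The implication from (c) to (a) is proved in the next section. Here we prove that (a) implies (b), in a form that will be used again.

A phase $g$ gives a canonical choice of the words $\xi$. For a block $B$ of level $k$, take its lowest flagged ancestor, say of level $k'$, and put $\xi_g(B)=\sigma_{k'}|\ell(k)$. If there is no flagged ancestor, let $\xi_g(B)$ consist of zeros. These words obey (R1). If infinitely many $B_k$ are flagged, (R1) allows no other choice.

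Call a regular phase \emph{broken} if infinitely many $B_k$ are breaks for $\xi_g$. If it is not broken, the words $\xi_g(B_k)$ eventually extend one another and converge to a question $x(g)$. These notions are Borel and do not depend on the origin.

\begin{lemma}\label{solve}
Let $F$ be a Borel map that answers every question in a Borel set $W$. Suppose that $X$ has a phased grid in which every phase $g$ is regular, and is either broken or satisfies $x(g)\in W$. Then $X$ has a Borel solution of $Y_R$.
\end{lemma}

\textbf{Proof}. Put $\xi=\xi_g$. On an orbit with broken phases let all the words $\eta$ consist of zeros. On any other orbit let them be the prefixes of $F(x(g))$. In both cases every block has infinitely many ancestors that are cuts. In the second case this is because $F(x(g))$ answers $x(g)$ and $\ell(k)$ takes all large values.

Let $B^*$ be the lowest ancestor of $B$ that is a cut, and put $\kappa(B)=\pi(p(B)-p(B^*))$. Define $\varepsilon_i$ and $\lambda$ by \eqref{parity}. If $B$ is not a cut and $A$ is its parent, then $B^*=A^*$, so $\kappa(B)=\lambda(B)$. We have obtained a labelling in a Borel way. Apply Proposition~\ref{fp}(b) and Lemma~\ref{structure}.\eproof

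\smallskip

Take $W=2^\N$ and a phased grid with regular phases. The lemma then shows that (a) implies (b).

\section{Asking a question}\label{asking}

Fix a Borel solution of $Y_R$ on $\Z_3^2$. For a question $x$, we want a point whose flagged ancestors spell $x$. We do not control where the solution puts its flags. Flags are rare, however, so a random choice of digits avoids them at the wrong levels. A generic choice of the remaining digits will hit them at infinitely many of the right levels.

We use three standard facts from~\cite[8.41, 17.25, 18.7]{kechris}. All spaces in them are Polish.

(F1) Almost all sections of a meagre subset of a product are meagre, in the sense of category (Kuratowski--Ulam).

(F2) If $E\subset X\times Z$ is Borel and $x\mapsto\nu_x$ is a Borel family of probability measures on $Z$, then $x\mapsto\nu_x(E_x)$ is Borel.

(F3) If all sections $E_x$ of such a set are nonmeagre, or if $\nu_x(E_x)>0$ for all $x$, then there is a Borel map $x\mapsto z(x)\in E_x$.

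\smallskip

\emph{Cells.} Put $n_0=k_0/2$. For $n\ge n_0$, let $Q_n$ be the largest power of $3$ not exceeding $L_{2n}$. Put $q_n=Q_{n+1}/Q_n$ and $A_n=\{0,\dots,q_n-1\}^2$. Every $z\in\Z_3^2$ has a unique expansion $\sum_{n\ge n_0}z_nQ_n$ with digits $z_n\in A_n$. An \emph{$n$-cell} is obtained by fixing the digits with indices at least $n$. It is a $Q_n\times Q_n$ square in one orbit. The $n$-cells inside an $(n+1)$-cell are indexed by $A_n$. A digit $a$ is \emph{even} if $\pi(a)=0$.

Let $M_n$ be the Borel set of all $z$ such that $B_{2n}(z)$ is flagged.

\begin{lemma}\label{cells}
For $n>n_0$, the following holds in every $(n+1)$-cell.

\textup{(a)} Some $n$-cell with an even digit is contained in $M_n$.

\textup{(b)} The fraction of $n$-cells that meet $M_n$ is $O(16^{-n})$, with an absolute constant.
\end{lemma}

\textbf{Proof}. Put $L=L_{2n}$ and $L'=L_{2n+1}=4^nL$. Then $L/3<Q_n\le L$ and $Q_{n+1}>100L'$. By the \emph{centre} of a flagged block of level $2n$ we mean the vertex with position $(L/2,L/2)$ in it.

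By \eqref{bilip}, the centres in an orbit are at least $8L'$ apart, and every point is within $7L'$ of a centre. The set $M_n$ contains the square of radius $3L$ around each centre, and is covered by the squares of radius $7L$.

Take a centre within $7L'$ of the middle of the $(n+1)$-cell. Its square of radius $3L$ lies inside that cell and contains two adjacent $n$-cells. One of them has an even digit, which proves~(a). For (b), only $O((Q_{n+1}/L')^2)$ centres lie within $7L$ of the $(n+1)$-cell, and each accounts for $O(1)$ of the $n$-cells. So the fraction is $O((Q_n/L')^2)=O(16^{-n})$.\eproof

\smallskip

\emph{Strategies.} Let $\omega$ be a random point of $\prod_nA_n$ with independent uniform coordinates. Let $\mathcal F_n$ be the space of measurable functions of $(\omega_m)_{m>n}$ whose values are even digits from $A_n$. We identify functions that agree almost everywhere, and take the probability of disagreement as the distance. Then $\mathcal F=\prod_n\mathcal F_n$ is a Polish space.

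For a question $x$, put
\[
H_x=\{n>n_0:\sigma_{2n}\text{ is a prefix of }x\}.
\]
This set is infinite, and so is its complement. For $f\in\mathcal F$, define a random point $z\in\Z_3^2$ by
\[
z_n=\begin{cases}f_n(\omega_{n+1},\omega_{n+2},\dots)&\text{if }n\in H_x,\\ \omega_n&\text{otherwise.}\end{cases}
\]
Let $\nu_{x,f}$ be its distribution. The law of finitely many digits depends continuously on $(x,f)$, so the map $(x,f)\mapsto\nu_{x,f}$ is continuous. Note that the digits of $z$ above $n$ depend only on the coordinates of $\omega$ above $n$.

\begin{lemma}\label{miss}
For all $x$ and $f$, almost surely $z\in M_n$ for only finitely many $n\notin H_x$.
\end{lemma}

\textbf{Proof}. For $n\notin H_x$ the digit $z_n$ is uniform and independent of the $(n+1)$-cell of $z$. So $\nu_{x,f}(M_n)=O(16^{-n})$ by Lemma~\ref{cells}(b). Apply the Borel--Cantelli lemma.\eproof

\begin{lemma}\label{hit}
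For every $x$ and comeagre many $f$, with probability at least $1/2$ we have $z\in M_n$ for infinitely many $n\in H_x$.
\end{lemma}

\textbf{Proof}. For $n\in H_x$ let $W_n=\{f:\nu_{x,f}(M_n)>1/2\}$. This set is Borel by (F2). Fix all components of $f$ except $f_n$. The $(n+1)$-cell of $z$ is then a fixed function of $(\omega_m)_{m>n}$. Let $f_n^*$ choose the first even digit whose $n$-cell is contained in $M_n$. Such a digit exists by Lemma~\ref{cells}(a), and the choice is measurable. Every $f_n$ at distance less than $1/2$ from $f_n^*$ puts $f$ in $W_n$. Thus each section of $W_n$ along the $n$th component has nonempty interior.

Suppose that for some $m$ the union of the sets $W_n$ with $n>m$ is not comeagre. Then it is meagre in some nonempty basic open set $U$. Choose $n\in H_x$, $n>m$, so large that $U$ does not restrict the $n$th component. By (F1), some section of $W_n$ along this component is meagre, a contradiction.

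So comeagre many $f$ lie in infinitely many $W_n$. For these $f$, the event $\limsup_{n\in H_x}M_n$ has probability at least $\limsup_{n\in H_x}\nu_{x,f}(M_n)\ge1/2$.\eproof

\begin{lemma}\label{notrigid}
For all $x$ and $f$, almost surely $z$ is not rigid.
\end{lemma}

\textbf{Proof}. Fix Borel representatives of the functions $f_n$. With $D$ and $\gamma$ as in Lemma~\ref{chess}, let $\Omega_j$ be the event that $z\in D$ and $\gamma(z)=j$. For $n\notin H_x$, let $T_n$ add $e_1$ to $\omega_n$ modulo $q_n$. This map preserves the measure. Outside an event of probability $1/q_n$, it changes the parity of $z_n$.

The only other digits of $z$ that may change have indices in $H_x$ below $n$, and these are even both before and after the change. All the $Q_m$ are odd. So, outside the exceptional event, $z$ moves by an integer vector $v$ with $\pi(v)=1$, and $T_n$ sends $\Omega_j$ into $\Omega_{1-j}$. Therefore
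$\Pr(\Omega_j\cap T_n^{-1}\Omega_j)\le1/q_n\to0$.

On the other hand, $\Omega_j$ can be approximated by events that depend on finitely many coordinates. Hence $\Pr(\Omega_j\cap T_n^{-1}\Omega_j)\to\Pr(\Omega_j)$. So $\Pr(\Omega_j)=0$ for both $j$.\eproof

\smallskip

\textbf{Proof} that (c) implies (a) in Theorem~\ref{simulation}. Let $E_x$ be the set of points $z$ that are not rigid, lie in infinitely many $M_n$, and lie in only finitely many $M_n$ with $n\notin H_x$. The set $\{(x,z):z\in E_x\}$ is Borel. By (R1), the words $\eta(B_k(z))$ converge to a sequence $y(z)$, which is a Borel function of $z$.

If $z\in E_x$, then $y(z)$ answers $x$. Indeed, infinitely many $B_k(z)$ are flagged, so these blocks exhaust the grid. Since $z$ is not rigid, infinitely many of them are cuts. For large $k$, the lowest flagged ancestor of $B_k(z)$ carries a prefix of $x$, so $\xi(B_k(z))=x|\ell(k)$ by (R1). Hence only finitely many of the cuts are breaks, and $R(x|\ell,y(z)|\ell)$ holds for infinitely many $\ell$.

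The set of pairs $(x,f)$ with $\nu_{x,f}(E_x)>0$ is Borel by (F2). Its section at each $x$ is comeagre by Lemmas~\ref{miss}--\ref{notrigid}. By (F3) there is a Borel map $x\mapsto f(x)$ with $\nu_{x,f(x)}(E_x)>0$. By (F3) again, there is a Borel map $x\mapsto z(x)\in E_x$. Put $F(x)=y(z(x))$.\eproof

\section{Hard questions}\label{hard}

It remains to show that condition (a) of Theorem~\ref{simulation} is $\Sigma^1_2$-hard. The $\Sigma^1_2$-completeness of Borel uniformization is due to Adams and Kechris~\cite{ak}. We need an effective version for $\Pi^0_2$ relations, and give a short proof of it.

\begin{proposition}\label{unif}
From a $\Sigma^1_2$ sentence $\varphi$ one can compute a predicate $R$ such that every question has an answer, and the answers can be chosen by a Borel map if and only if $\varphi$ is true.
\end{proposition}

\textbf{Proof}. Put $\varphi$ in the normal form ``there is $a\in2^\N$ such that $T_a$ is well founded''. Here $T_a\subset\N^{<\N}$ is a nonempty tree, uniformly computable from $a$.

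Fix a computable enumeration $t_0,t_1,\dots$ of $\N^{<\N}$. A question $x$ defines a tree $S_x$. It consists of the root and of all sequences whose nonempty prefixes $t_n$ all satisfy $x(n)=1$. Every nonempty tree arises in this way.

Fix also a computable list of the clopen subsets of $2^\N$ in which each set appears infinitely often. For a nonempty sequence $t$, let $K_t$ be the set whose index is the last entry of $t$. For the root, let $K_t=2^\N$. An \emph{evaluation} of a tree $S$ at a point $x$ is a map $e\colon S\to\{0,1\}$ such that
\[
e(t)=1\iff x\in K_t\text{ and }e(t')=0\text{ for all children }t'\text{ of }t.
\]
A well-founded tree has exactly one evaluation at each point. It \emph{represents} the set of points at which the root gets the value $1$. Every Borel set is represented by some well-founded tree, since the Borel sets are generated from the clopen sets by taking complements of countable unions.

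Let $P(x,y)$ say that $y$ encodes one of the following two objects, with its first bit telling which:

(i) an evaluation of $S_x$ at $x$;

(ii) a sequence $a\in2^\N$ and the graph of a map $m\colon T_a\to S_x$ that sends proper extensions to proper extensions.

\noindent This is a $\Pi^0_2$ relation, uniformly in $\varphi$. Every $x$ has such a $y$. If $S_x$ is well founded we use (i), and otherwise we map $T_a$ along an infinite branch.

Write $P$ as $\forall i\,\exists j\,P_0(i,j,x,y)$ with $P_0$ computable. Consider the machine that searches for witnesses $j$ for $i=0,1,2,\dots$ in turn, and reads at most $\ell$ bits of $x$ and $y$ in its first $\ell$ steps. Let $R(x|\ell,y|\ell)$ mean that it finds a new witness at step $\ell$. This predicate is computable in polynomial time, and $y$ answers $x$ exactly when $P(x,y)$ holds.

Suppose that $\varphi$ is true. Fix $a$ such that $T_a$ is well founded, of rank $\alpha$. Give rank $\infty$ to the nodes of $S_x$ that lie on infinite branches. By induction on the countable ordinal $\beta$, the condition ``$t$ is a node of $S_x$ of rank at least $\beta$'' is Borel in $x$.

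If the root of $S_x$ has rank less than $\alpha$, we use (i). On this set the evaluation is Borel in $x$, again by induction on the rank. Otherwise we use (ii). Send the root to the root, and send each child $t'$ of $t$ to the first child of $m(t)$ whose rank is at least that of $t'$. Such a child exists, because the rank of $m(t)$ is at least that of $t$. This gives a Borel choice of answers.

Suppose now that $\varphi$ is false and that a Borel map $F$ answers all questions. Let $B$ be the Borel set of all $x$ such that $F(x)$ is of type (i) and gives the root the value $0$. Choose $x$ such that $S_x$ is well founded and represents $B$. An answer of type (ii) would make $T_a$ well founded, so $F(x)$ is the evaluation of $S_x$ at $x$. The root gets the value $1$ if and only if $x\in B$, that is, if and only if it gets the value $0$. This is a contradiction.\eproof

\smallskip

\textbf{Proof} of Theorem~\ref{main}. The upper bound was explained in the introduction. Given $\varphi$, compute $R$ by Proposition~\ref{unif}, then compute $Y_R$ and recode it as a tile set. By Theorem~\ref{simulation}, this tile set is Borel if and only if $\varphi$ is true.\eproof

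\section{Category, measure and higher dimensions}\label{other}

A system of rules is \emph{solvable modulo meagre sets} if every free Borel action on a Polish space has a Borel solution on some invariant comeagre Borel set. It is \emph{solvable modulo null sets} if, for every free Borel action and every Borel probability measure, there is a Borel solution on some invariant Borel set of full measure.

\begin{theorem}\label{separation}
\textup{(a)} Some tile set is solvable modulo meagre sets and modulo null sets, but is not Borel.

\textup{(b)} Some tile set is solvable modulo meagre sets, but has no measurable solution on any Bernoulli shift over $\Z^2$.
\end{theorem}

\textbf{Proof}. First we show that $Y_R$ is solvable modulo meagre sets for every $R$. The regular broken phases form an invariant comeagre subset of $G$. Indeed, any finite list of digits can be continued so that two successive flags carry incomparable words, and this produces a break.

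Take a phased grid on $X$, and let $g(z)$ be the phase of the vertex nearest to $z$. For each $z$, the phase $g(z)+c$ is regular and broken for comeagre many $c\in G$. By the Kuratowski--Ulam theorem, a single $c$ works for comeagre many $z$. These $z$ form an invariant Borel set. Add $c$ to all phases and apply Lemma~\ref{solve} with $W=\emptyset$.

For (a), take $R$ from Proposition~\ref{unif} with $\varphi$ false. Then $Y_R$ is not Borel. A Haar-random phase has independent uniform digits. So almost surely it is regular and only finitely many $B_k$ are flagged, in which case it is not broken and its question is $000\dots$. By Fubini's theorem, for any probability measure on $X$ there is $c$ such that $g(z)+c$ has these properties for almost all $z$. The question $000\dots$ has an answer, so Lemma~\ref{solve} applies with $W=\{000\dots\}$.

For (b), let $R$ be identically false, so that every cut is flagged. Suppose that a Bernoulli shift has a measurable solution. We may assume that it is Borel on an invariant set of full measure. As in Lemma~\ref{cells}, the set $M_n$ has density $O(16^{-n})$ in every orbit, and hence has measure $O(16^{-n})$. So almost every point has only finitely many ancestors that are cuts.

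Similarly, consider the points whose nearest vertex is within $m$ steps of the border of its level-$k$ block. They have measure $O(m/L_k)$, so the blocks exhaust the grid almost surely. Thus almost every point is rigid. By Lemma~\ref{chess}, the function $(-1)^\gamma$ changes sign under $e_1$ and is invariant under $2e_1$. This contradicts the ergodicity of the shift by $2e_1$.\eproof

\smallskip

Finally, Theorem~\ref{main} holds on $\Z^d$ for every $d\ge2$. Impose $Y_R$ separately on each plane parallel to $\Z^2\times\{0\}$. If $Y_R$ is Borel, we solve these rules by restricting a given action to $\Z^2$. Conversely, a Borel solution on $\Z_3^2\times\Z^{d-2}$ restricts to a Borel solution of $Y_R$ on $\Z_3^2$. The upper bound is the same as before.

\end{document}
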